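# Canonical connections on spaces of rational maps, and nonabelian Poincaré duality for algebraic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve and $G$ a reductive group, over any field or over a base such as $\mathbb Z_p$. We prove that every map from the Beilinson–Drinfeld Grassmannian $\mathrm{Gr}_{G,\mathrm{Ran}}$ to a locally Noetherian algebraic stack with quasi-affine diagonal factors uniquely through $\mathrm{Bun}_G$. The two also have the same perfect complexes, and the same coherent, Hodge and torsion étale cohomology. As an application, Grothendieck's existence theorem holds for $\mathrm{Bun}_G$ in every characteristic. The main step is that every quasicoherent complex on a space of rational maps to a smooth variety has a canonical connection. We also show that in positive characteristic the Ran space of the affine line is not simply connected.

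## 1. Introduction

### 1.1. The Ran Grassmannian

Let $X$ be a smooth projective curve. The prestack $\mathrm{Ran}(X)$ parameterizes nonempty finite sets of points of $X$. The Ran Grassmannian $\mathrm{Gr}_{G,\mathrm{Ran}}$ parameterizes such a set together with a $G$-bundle trivialized away from it. Keeping only the bundle gives a map
$$\pi:\mathrm{Gr}_{G,\mathrm{Ran}}\to \mathrm{Bun}_G .$$
The source is built from local data, so any invariant preserved by $\pi$ satisfies a local-to-global principle.

In topology, nonabelian Poincaré duality says that the analogue of $\pi$ is a homotopy equivalence. In algebraic geometry, $\pi$ has been studied one invariant at a time. Gaitsgory treated D-modules in characteristic zero [G1]. Gaitsgory and Lurie treated $\ell$-adic homology, as a main step in their proof of Weil's conjecture on Tamagawa numbers [GL]. Functions and line bundles appear in [BD2, 4.3], [Z, 4.3] and [TZ]. The last of these motivated Tao's theorems on $\mathrm{Ran}(X)$ itself [T]: flat sheaves on it have canonical connections, and line bundles on it are trivial.

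Our aim is a statement closer to the topological one, in which the coefficients are themselves spaces.

### 1.2. Main results

We work over a Noetherian ring $A$ with a dualizing complex, for example a field, a finitely generated ring, or a complete local ring. Let $X$ be smooth and projective over $A$, with geometrically connected fibers of positive dimension.

**(1)** Let $X$ be a curve and $G$ a reductive group over $A$. Then the following hold, and continue to hold after any base change on $\mathrm{Bun}_G$. (Theorem 6 and Proposition 2.2)

- For every locally Noetherian algebraic stack $Z$ with quasi-affine diagonal,
$$\mathrm{Maps}(\mathrm{Bun}_G,Z)\xrightarrow{\ \sim\ }\mathrm{Maps}(\mathrm{Gr}_{G,\mathrm{Ran}},Z).$$
- The functor $\pi^*$ is an equivalence on vector bundles, on perfect complexes, and on almost perfect complexes. It is fully faithful on all quasicoherent complexes.
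- The map $\pi$ induces isomorphisms on Hodge cohomology, and on étale cohomology with coefficients in any sheaf of $\mathbb Z/n$-modules. Here $n$ need not be invertible.

This is deduced from two statements about the space $\mathrm{Rat}(Y)$ of rational sections of a scheme $Y\to X$. In both, $X$ may have any dimension.

**(2)** If $Y$ is smooth over $X$, then $\mathrm{Rat}(Y)$ and its de Rham prestack have the same derived category of quasicoherent sheaves. (Theorem 3)

**(3)** If $Y$ is covered by retracts of open subsets of affine spaces, in the sense of condition (R) of Section 4, then $\mathrm{Rat}(Y)\to\operatorname{Spec}A$ has all the properties listed in (1). (Theorem 4)

The proof of (1) also uses that $\mathrm{Ran}(X)\to \operatorname{Spec}A$ has these properties (Theorem 5). For this, properness cannot be dropped:

**(4)** Over an algebraically closed field of characteristic $p$, a finite group is the Galois group of a connected étale cover of $\mathrm{Ran}(\mathbb A^1)$ if and only if it is generated by its Sylow $p$-subgroups. (Theorem 7)

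**1.2.1. Discussion of (1).** The étale assertion for $n$ invertible in a base field is due to Gaitsgory and Lurie. In characteristic zero, the coherent cohomology of $\mathrm{Bun}_G$ was studied through $\pi$ in [G1] and [Ro]. The main new points are that all almost perfect complexes and all maps to $Z$ descend along $\pi$, and that the characteristic is unrestricted. For instance, torsors under any affine algebraic group descend, as do Azumaya algebras and finite étale covers.

Since $\mathrm{Gr}_{G,\mathrm{Ran}}$ is a colimit of proper schemes, (1) forces $\mathrm{Bun}_G$ to behave like a proper scheme. We deduce Grothendieck's existence theorem and a finiteness theorem for $\mathrm{Bun}_G$ in 6.3.

**1.2.2. Discussion of (2).** This is an analogue of Tao's theorem on connections, with no flatness or boundedness hypothesis. The closest earlier result is Rozenblyum's description, in characteristic zero, of D-modules on $\mathrm{Bun}_G$ through infinitesimal Hecke modifications [Ro]. We obtain a version of that description in all characteristics in 6.4.

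**1.2.3. Discussion of (3).** The homological case goes back to Drinfeld and Gaitsgory [G1]. See also [Bar], and [E] for a version in $\mathbb A^1$-homotopy theory. Those arguments treat affine spaces as contractible, which is false for coherent or $p$-torsion coefficients.

We use instead the following observation. If $w$ is a nonconstant rational function on $X$, then
$$\gamma(t)=\frac{t}{t+w}$$
is a rational function on $X$ for *every* $t\in\mathbb P^1$, with $\gamma(0)=0$ and $\gamma(\infty)=1$. Thus $0$ and $1$ are joined by a complete rational curve inside the function field.

We use this curve twice. First, it contracts formal neighborhoods, which gives (2). By (2), almost perfect complexes are constant along every $\mathbb P^1$, so the same curve then contracts the whole space. The general idea of replacing $\mathbb A^1$-homotopies by $\mathbb P^1$-homotopies is familiar from motivic homotopy theory, see [AHI].

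By a theorem of Banecki [Ban, Thm. 1.7], (3) applies to rational maps into any smooth retract rational variety over an algebraically closed field. This includes the class of targets proposed in [G1, 0.5].

**1.2.4. Discussion of (4).** It follows that the relative Picard theorem of [T, Sect. 6] fails for $X=\mathbb A^1$ and $S=\operatorname{Spec}k[\epsilon]/\epsilon^2$ in characteristic $p$, see 7.2. We do not use that theorem. The results of [T] which we do use are independent of it.

### 1.3. Overview of the paper

Section 2 defines contractible morphisms and shows that they have the properties in (1). Sections 3 and 4 prove (2) and (3). Section 5 treats the Ran space, using Tao's vanishing theorem for excisive functors. Section 6 proves (1) and gives the applications. Section 7 proves (4).

### 1.4. Notations

A *test scheme* is an affine scheme of finite type over $A$. A *prestack* is a presheaf of $\infty$-groupoids on test schemes. Unlabeled products are over $A$. Limits, pullbacks of complexes, and tensor products are derived.

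For a prestack $\mathcal Y$, put $\mathrm D(\mathcal Y)=\lim_{T\to\mathcal Y}\mathrm D(T)$, where $\mathrm D(T)$ is the unbounded derived $\infty$-category. The subcategory $\mathrm{APerf}(\mathcal Y)$ consists of objects whose value on each $T$ is bounded above with coherent cohomology. An object is *constant* if it is pulled back from the base under discussion.

We put $\mathcal Y_{\mathrm{dR}}(T)=\mathcal Y(T_{\mathrm{red}})$. For $\mathcal Y\to\mathcal S$, we put $\mathcal Y_{\mathrm{dR}/\mathcal S}=\mathcal Y_{\mathrm{dR}}\times_{\mathcal S_{\mathrm{dR}}}\mathcal S$.

Let $\mathrm{FS}$ be the category of nonempty finite sets and surjections. We have $\mathrm{Ran}(X)=\operatorname{colim}_{I\in \mathrm{FS}^{\mathrm{op}}}X^I$, see [T, 3.1]. The letter $\Omega$ without a superscript denotes an algebraically closed field.

## 2. Contractible morphisms

### 2.1. Coefficient systems

A *coefficient system* over a test scheme $T$ is one of the following functors $\mathcal F$ on test schemes $T'$ over $T$:

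- (a) $R\Gamma(T',F|_{T'})$, for $F\in \mathrm D(T)$.
- (b) $R\Gamma(T',\wedge^iL_{T'/A})$, for $i\ge0$.
- (c) $R\Gamma_{\text{ét}}(T',F|_{T'})$, for an étale sheaf $F$ of $\mathbb Z/n$-modules on $T$.
- (d) $\mathrm{APerf}(T')$.

Each satisfies fppf descent; for (b), see [BMS, Thm. 3.1]. We extend $\mathcal F$ to prestacks over $T$ by taking limits.

**Definition.** A morphism $\mathcal Y\to\mathcal S$ is *contractible* if, for every test scheme $T\to \mathcal S$ and every coefficient system $\mathcal F$ over $T$, the map $\mathcal F(T)\to\mathcal F(\mathcal Y\times_{\mathcal S}T)$ is an equivalence.

This property is stable under base change, composition and retracts. By descent, it is fppf local on the target.

### 2.2. Consequences of contractibility

We use the following form of Tannaka duality [BHL, Thm. 1.4 and its variant for $\mathrm{APerf}$]. Let $Z$ be a Noetherian algebraic stack with quasi-affine diagonal. Then maps from an affine scheme $T$ to $Z$ are equivalent to symmetric monoidal functors $\mathrm{APerf}(Z)^{\le0}\to\mathrm{APerf}(T)^{\le0}$ which preserve finite colimits. By passing to limits, $T$ may be replaced by any prestack.

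**Proposition.** *A contractible morphism $p:\mathcal Y\to\mathcal S$ has all the properties asserted for $\pi$ in* (1).

*Proof.* Passing to limits, we may assume that $\mathcal S=T$ is a test scheme. Full faithfulness follows from (a) by adjunction. The assertions about Hodge cohomology, étale cohomology and $\mathrm{APerf}$ are (b), (c) and (d).

By (a), the fiber of $p$ over each closed point is nonempty. Whether an almost perfect complex on $T$ is connective, perfect, or a vector bundle can be checked at closed points. So these properties are detected by $p^*$. This gives the assertions about perfect complexes and vector bundles. By Tannaka duality, it also gives the assertion about Noetherian $Z$.

For locally Noetherian $Z$, it now suffices to show that every $f:\mathcal Y\to Z$ lands in a quasicompact open substack. Let $Z_0$ be such an open, with reduced complement $C$. Then $f^*\mathcal O_C\simeq p^*E$ for some connective $E\in \mathrm{APerf}(T)$. Hence $f^{-1}(Z_0)=p^{-1}(T_0)$, where $T_0=T\smallsetminus\operatorname{Supp}H^0(E)$. As $Z_0$ grows, the opens $T_0$ form a directed family containing all closed points. So one of them is $T$. ∎

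### 2.3. The projective line

**Lemma.** *Let $E\in\mathrm D(\mathbb P^1_T)$.*

1. *If $E$ is constant on $\mathbb P^1_{T_{\mathrm{red}}}$, then $E$ is constant.*
2. *If $E$ is almost perfect and is pulled back from $(\mathbb P^1_T)_{\mathrm{dR}/T}$, then $E$ is constant.*
3. *For $\mathcal F$ of type* (a), (b) *or* (c), *and any prestack $\mathcal Y$ over $T$, the restrictions $i_0^*,i_\infty^*:\mathcal F(\mathcal Y\times\mathbb P^1)\to\mathcal F(\mathcal Y)$ are homotopic.*

*Proof.* By Beilinson's decomposition, $\mathrm D(T)\to \mathrm D(\mathbb P^1_T)$ is fully faithful, and $E$ is constant if and only if $R\Gamma(E(-1))=0$. This complex commutes with base change. A complex which vanishes modulo a nilpotent ideal is zero, which proves part 1.

In part 2, $R\Gamma(E(-1))$ is almost perfect. By Nakayama's lemma we may work on a geometric fiber. The projections from the infinitesimal neighborhoods of the diagonals to $\mathbb P^1$ are flat. So the cohomology sheaves of $E$ are coherent stratified sheaves, hence vector bundles.

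These bundles are trivial. In characteristic zero, each summand $\mathcal O(a)$ inherits a connection, so $a=0$. In characteristic $p$, a stratified bundle is a pullback under every power of Frobenius [Gi, Thm. 1.3], so again $a=0$. Therefore $R\Gamma(E(-1))=0$.

For part 3, it suffices to give a homotopy which is natural in test schemes. In type (a), both maps are inverse to pullback along the projection $\mathrm{pr}$. In type (b), the Künneth formula gives one extra summand, involving $\Omega^1_{\mathbb P^1}$, and both maps kill it.

In type (c), assume that $n$ is a power of a prime $\ell$, and let $j:T[1/\ell]\to T$. By proper base change,
$$R\mathrm{pr}_*\mathrm{pr}^*F\simeq F\oplus j_!j^*F(-1)[-2],$$
compatibly with base change in $T$. The second summand is included through $c_1(\mathcal O(1))$. Both restrictions kill it, because $\mathcal O(1)$ is trivial along $0$ and $\infty$. ∎

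## 3. Canonical connection on spaces of rational sections

A *domain* in $X_T$ is an open subscheme meeting every fiber over $T$. Domains are schematically dense, and the intersection of two domains is a domain. Let $S$ be a test scheme, and let $Y$ be separated and of finite type over $X_S$. For $T\to S$, define
$$\mathrm{Rat}(Y)(T)=\operatorname*{colim}_{W\subset X_T\text{ a domain}}\mathrm{Hom}_{X_S}(W,Y).$$
This is a Zariski sheaf of sets. We abbreviate $\mathrm{Rat}(\mathbb A^n\times X_S)$ to $K^n$.

Call $\mathcal Y\to\mathcal S$ a $\mathrm D$*-equivalence* if $\mathrm D(T)\simeq\mathrm D(\mathcal Y\times_{\mathcal S}T)$ for all $T\to\mathcal S$. This condition is Zariski local on the target, and it implies that $\mathrm D(\mathcal S)\simeq\mathrm D(\mathcal Y)$.

**Theorem 3.** *If $Y$ is smooth over $X_S$, then $\mathrm{Rat}(Y)\to\mathrm{Rat}(Y)_{\mathrm{dR}/S}$ is a $\mathrm D$-equivalence.*

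### 3.1. Open subschemes

If $V\subset Y$ is open, then $\mathrm{Rat}(V)\subset\mathrm{Rat}(Y)$ is an open subfunctor. Indeed, for a $T$-point $f:W\to Y$, its preimage in $T$ is the image of $f^{-1}(V)$ under the open map $X_T\to T$. Opens which cover $Y$ over some domain give an open cover of $\mathrm{Rat}(Y)$.

### 3.2. A complete path from 0 to 1

Fix a relatively very ample line bundle $L$ on $X$ whose positive powers have no higher cohomology on the fibers. Zariski locally on $S$, choose two sections of $L$ which are linearly independent on each fiber. Their ratio $w\in K(S)$ is nonconstant on every geometric fiber. For $m\ge1$, define
$$\gamma_m:\mathbb P^1_S\to K,\qquad [a:b]\mapsto\frac{a}{a+bw^m}.$$
The denominator is not identically zero on any geometric fiber of $X\times \mathbb P^1_S\to\mathbb P^1_S$, so $\gamma_m$ is a morphism. It sends $0=[0:1]$ to $0$, and $\infty=[1:0]$ to $1$.

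### 3.3. Nilpotent rational functions

Define $N\subset K$ by $N(T)=\ker(K(T)\to K(T_{\mathrm{red}}))$. This is an ideal.

**Lemma.** *The projection $p:N^n_T\to T$ induces an equivalence on $\mathrm D$.*

*Proof.* We may assume that $w$ exists. Let $z$ be the zero section, and define
$$h:N^n_T\times\mathbb P^1\to N^n_T,\qquad h(f,t)=\gamma_1(t)f.$$
Take $E\in\mathrm D(N_T^n)$. For any $T'\to N^n_T$, the resulting map $\mathbb P^1_{T'}\to N^n_T$ is zero on $\mathbb P^1_{T'_{\mathrm{red}}}$, because that scheme is reduced. By Lemma 2.3, part 1, the pullback of $E$ to $\mathbb P^1_{T'}$ is constant.

Thus $h^*$ factors through the fully faithful functor $\mathrm D(N^n_T)\to\mathrm D(N^n_T\times\mathbb P^1)$. It follows that
$$\mathrm{id}=i_\infty^*h^*\simeq i_0^*h^*=p^*z^*.$$
We also have $z^*p^*=\mathrm{id}$. ∎

### 3.4. Proof of Theorem 3

A $T$-point of the target is a map $T\to S$ together with $f_0\in\mathrm{Rat}(Y)(T_{\mathrm{red}})$. The fiber over it is the functor of lifts of $f_0$.

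By 3.1, after shrinking $T$ and $Y$ we may assume that there is an étale map $Y\to\mathbb A^n\times X_S$ over $X_S$. Lifts of $f_0$ are then the same as lifts of its image $g_0\in K^n(T_{\mathrm{red}})$.

After shrinking $T$ again, $g_0$ is defined on an affine domain, so it has a lift $g\in K^n(T)$. Subtracting $g$ identifies the fiber with $N^n_T$. Now apply Lemma 3.3. ∎

## 4. Contractibility of spaces of rational sections

Consider the following condition on $Y\to X_S$.

**(R)** Fppf locally on $S$, there are opens $V_1,\dots,V_r\subset Y$ which cover $Y$ over some domain and whose intersection surjects onto $S$. Each $V_j$ is a retract, over $X_S$, of an open subscheme of some $\mathbb A^{n}\times X_S$.

**Theorem 4.** *If $Y$ satisfies* (R), *then $\mathrm{Rat}(Y)\to S$ is contractible.*

### 4.1. Reduction to open subsets of affine space

Let $\rho:U_j\to V_j$ be a retraction as in (R). Any open $V\subset V_j$ is a retract of $\rho^{-1}(V)$. This applies to the intersections of the $V_j$, which all surject onto $S$.

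By 3.1 and Zariski descent, it therefore suffices to treat an open $U\subset\mathbb A^n\times X_S$ which surjects onto $S$. Put $M=\mathrm{Rat}(U)$.

The image of $U$ in $\mathbb A^n_S$ is open, so it has a section étale locally on $S$. Translating by that section, we may assume that $0\in M(S)$. After localizing further, we may also assume that we have:

- a function $w$ as in 3.2;
- an affine domain $W$, and a polynomial $P\in\mathcal O(W)[z_1,\dots,z_n]$ with $P(0)$ invertible, such that $\{P\neq0\}\subset U$.

### 4.2. An exhaustion

Consider tuples $(s_0,\dots,s_n)$ of sections of $L^d$ such that $s_0$ is nonzero on each fiber and $(s_i/s_0)_i$ belongs to $M$. They form an open subscheme $B_d$ of a vector bundle over $S$. Let $M_d\subset M$ be the image of $B_d$ as a Zariski sheaf. Then $0\in M_1\subset M_2\subset\cdots$.

We have $M=\bigcup_d M_d$. Indeed, take $f\in M(T)$. Locally on $T$, ampleness provides a section $s$ of a power of $L$ whose nonvanishing locus is a domain on which $f$ is regular. Then $s^ef$ extends to $X_T$ for large $e$. Finitely many such opens cover $T$.

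### 4.3. Contracting a bounded family

**Lemma.** *For every $d$ there are $m$ and $d'>d$ such that $h(f,t)=\gamma_m(t)f$ defines a map $M_d\times\mathbb P^1\to M_{d'}$.*

*Proof.* It suffices to show that $B_d\times\mathbb P^1$ maps into $M$, since quasicompactness then provides $d'$. As $M$ is open in $K^n$, we may check this on $\Omega$-points $(f,t)$. It is clear for $t=0$ and $t=\infty$.

For a rational function $g$ on $X_\Omega$, let $\mathrm{ht}(g)$ be the degree of its polar divisor with respect to $L$. Both $\mathrm{ht}(g+g')$ and $\mathrm{ht}(gg')$ are at most $\mathrm{ht}(g)+\mathrm{ht}(g')$. Also $\mathrm{ht}(1/g)=\mathrm{ht}(g)$.

Write $P(uf)=\sum_{i=0}^e c_iu^i$ with $c_e\ne0$. This is possible because $P(0)\neq0$. The integer $e$ and the heights of the $c_i$ are bounded independently of $\Omega$ and of $f\in B_d(\Omega)$.

Let $u$ be a root of this polynomial in the function field of $X_\Omega$. Along each prime divisor, the pole order of $u$ is at most the largest pole order of the $c_i/c_e$. Hence
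$$\mathrm{ht}(u)\le\sum_i\big(\mathrm{ht}(c_i)+\mathrm{ht}(c_e)\big)\le C,$$
for a constant $C$ depending only on $d$.

For $t\neq0,\infty$, we have $\mathrm{ht}(\gamma_m(t))=\mathrm{ht}(w^m)\ge m$. So if $m>C$, then $P(\gamma_m(t)f)\neq0$. This implies that $\gamma_m(t)f\in M$. ∎

### 4.4. Proof of Theorem 4

After reindexing, we may take $d'=d+1$. Base change to a test scheme $T$, and let $\mathcal F$ be a coefficient system over $T$. Write $p$ for the projections to $T$ and $z$ for the zero sections.

We use a formal observation. Suppose that a tower $(\mathcal C_d)$ has compatible maps $p^*:\mathcal C\to\mathcal C_d$ and $z^*:\mathcal C_d\to\mathcal C$ with $z^*p^*=\mathrm{id}$. Suppose also that every transition map is homotopic to $p^*z^*$. Then $p^*:\mathcal C\to\lim\mathcal C_d$ is an equivalence. Indeed, inserting $\mathcal C$ between consecutive terms does not change the limit, and the inserted terms form a constant cofinal subtower.

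For types (a), (b) and (c), take $\mathcal C_d=\mathcal F(M_d)$. The transition map is $i_\infty^*h^*$. By Lemma 2.3, part 3, it is homotopic to $i_0^*h^*=p^*z^*$.

For type (d), let $\mathcal C_d\subset\mathrm{APerf}(M_d)$ be the full subcategory of objects whose pullback along every $T$-morphism $\mathbb P^1_{T'}\to M_d$ is constant. Here $T'$ ranges over test schemes over $T$.

By Theorem 3, every object of $\mathrm{APerf}(M)$ is pulled back from $M_{\mathrm{dR}/T}$. Any composite $\mathbb P^1_{T'}\to M\to M_{\mathrm{dR}/T}$ factors through $(\mathbb P^1_{T'})_{\mathrm{dR}/T'}$. By Lemma 2.3, part 2, every object of $\mathrm{APerf}(M)$ therefore restricts to an object of $\mathcal C_d$. Hence $\mathrm{APerf}(M)=\lim\mathcal C_d$.

On $\mathcal C_{d+1}$, the functor $h^*$ factors through the full embedding $\mathrm D(M_d)\to\mathrm D(M_d\times\mathbb P^1)$. So again $i_\infty^*h^*\simeq i_0^*h^*=p^*z^*$, and the observation applies. ∎

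## 5. Contractibility of $\mathrm{Ran}(X)$

To pass from rational trivializations to the Ran Grassmannian, we need the following.

**Theorem 5.** *The map $\mathrm{Ran}(X)\to\operatorname{Spec}A$ is contractible.*

Fix a test scheme $T=\operatorname{Spec}R$. Working étale locally on $A$, we may assume that there is a point $x\in X(T)$. Then $X_T^I$ is contravariantly functorial in the pointed set $I_+=I\sqcup\{*\}$.

### 5.1. Polynomial functors

Let $e_i:I_+\to I_+$ send $i$ to $*$ and fix the other elements. A functor $\Phi$ from pointed finite sets to an abelian category is *polynomial of degree $\le n$* if the idempotent $\prod_{i\in I}(1-\Phi(e_i))$ is zero whenever $|I|>n$. This property is preserved by subquotients, extensions and additive functors.

**Lemma.**

1. *Let $\Phi$ take values in $\mathrm D(\mathbb Z)^{\ge m}$ for some $m$, and suppose that each $H^j\Phi$ is polynomial. Then $\lim_{\mathrm{FS}}\Phi(I_+)\simeq\Phi(*)$.*
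2. *Let $C$ take values in perfect $R$-complexes of Tor-amplitude $\ge0$. Suppose that $H^j(C\otimes F)$ is polynomial for every $j$ and every $R$-module $F$. Then $\lim_{\mathrm{FS}}\,(C(I_+)\otimes F)\simeq C(*)\otimes F$ for every $F\in\mathrm D(R)$.*

*Proof.* For part 1, the spectral sequence of the limit reduces us to a polynomial functor to abelian groups, of degree $\le n$ say. Tao's theorem [T, Thm. 2.3.3] gives the conclusion for any uniformly bounded below functor to $\mathrm D(\mathbb Z)$ which is $n$-excisive. This means that, for finite sets $(I_b)_{b\in B}$ with $|B|>n$, the cube of projections $B'\mapsto\Phi((\bigsqcup_{b\in B'}I_b)_+)$ is homotopy cartesian.

The idempotents $\Phi(e_i)$ split this cube into summands indexed by subsets $J\subset\bigsqcup I_b$ with $|J|\le n$. Each $J$ misses some $I_b$. In the corresponding summand, all edges in the direction $b$ are isomorphisms. So the cube is homotopy cartesian.

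Part 2 follows from part 1 when $F$ is bounded below. In general $F=\lim_j\tau^{\ge-j}F$, and tensoring with a perfect complex preserves limits. ∎

### 5.2. Coefficients of types (a), (b) and (c)

The point $x$ gives a splitting
$$C:=\bigoplus_aR\Gamma(X_T,\Omega^a_{X_T/T})[-a]=R\oplus\overline C .$$
Since the fibers of $X$ are proper, smooth and geometrically connected, $\overline C$ is perfect of Tor-amplitude $\ge1$.

By the Künneth formula, the corresponding complex for $X_T^I$ is $C^{\otimes I}$. The idempotent of 5.1 cuts out $\overline C^{\otimes I}$, which has Tor-amplitude $\ge|I|$. So Lemma 5.1 gives, for every $F\in \mathrm D(R)$,
$$\lim_{\mathrm{FS}}\big(R\Gamma(X^I_T,\Omega^a_{X^I_T/T})\otimes F\big)\simeq\begin{cases}F&a=0,\\0&a>0.\end{cases}$$
This settles type (a). It also settles type (b), because $\wedge^iL_{X^I_T/A}$ has a natural finite filtration with graded pieces $\Omega^a_{X^I_T/T}\otimes\wedge^{i-a}L_{T/A}$.

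For type (c), the $b$-th direct image of $F$ along $X^I_T\to T$ is polynomial of degree $\le b$ in $I_+$. By proper base change this can be checked on stalks. There we filter the coefficients by vector spaces over prime fields and apply the Künneth formula. By the Leray spectral sequence, each $H^j_{\text{ét}}(X^I_T,F)$ is polynomial, and Lemma 5.1 applies.

The rest of this section treats type (d).

### 5.3. Complexes on the infinitesimal Ran space

In this subsection and the next, the base is $\Omega$. Let $D^I_d$ be the $d$-th infinitesimal neighborhood of the origin in $(\mathbb A^n)^I$, and put $\mathcal R=\operatorname{colim}_{d,I}D^I_d$. The following is a derived version of [T, Prop. 4.1.5], proved with the same filtration.

**Lemma.** *For every prestack $\mathcal S$, the projection $p:\mathcal R\times\mathcal S\to\mathcal S$ induces an equivalence on $\mathrm D$.*

*Proof.* We may assume that $\mathcal S$ is affine. Let $E_0$ be the restriction of $E\in\mathrm D(\mathcal R\times\mathcal S)$ to the origin. The complex $R\Gamma(D^I_d\times\mathcal S,E)$ has a finite filtration, natural in $I$, with graded pieces
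$$\mathrm{Sym}^j(\Omega^{\oplus n\times I})\otimes_\Omega E_0,\qquad0\le j\le d.$$
The functor $\mathrm{Sym}^j(\Omega^{\oplus n\times I})$ is polynomial, and for $j>0$ it vanishes at $I=\emptyset$. By Lemma 5.1, only $j=0$ contributes to the limit over $I$.

Hence restriction to the origin gives $p_*E\simeq E_0$. So the unit of the adjunction is an isomorphism. The counit is an isomorphism at the origin, and therefore on every nilpotent thickening of it. ∎

### 5.4. Geometric fibers

**Lemma.** *Over $\Omega$, every $E\in\mathrm{APerf}(\mathrm{Ran}(X))$ is constant.*

*Proof.* Let $y\in X^I(\Omega)$ have $r$ distinct coordinates. Choose formal coordinates on $X$ at each of them. Taking unions gives a map $\mathcal R^r\to\mathrm{Ran}(X)$, through which the formal neighborhood of $y$ maps. By Lemma 5.3, applied $r$ times, $E$ is constant on that neighborhood.

So the cohomology modules of $E|_{X^I}$ become free over $\widehat{\mathcal O}_y$, for every $y$. They are therefore locally free, and they commute with pullback. Thus each $H^j(E)$ is a vector bundle $V$ on $\mathrm{Ran}(X)$. We claim that $V$ is trivial.

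By the main theorem of [T, Sect. 4], flat quasicoherent sheaves on $\mathrm{Ran}(X)$ descend to $\mathrm{Ran}(X)_{\mathrm{dR}}$. So the bundles $V|_{X^I}$ have compatible stratifications.

Let $\Pi$ be the Tannakian group of stratified bundles on $(X,x)$. The homotopy sequence of these groups is exact for smooth projective morphisms with geometrically connected fibers, in any characteristic [dS, Thm. 1]. Applied to projections, this shows that the group of $X^I$ is $\Pi^I$. We obtain representations $\rho_I:\Pi^I\to\mathrm{GL}(V_x)$ compatible with all diagonals and permutations.

For a point $g$ of $\Pi$, put $a=\rho_2(g,1)$. Compatibility gives
$$\rho_3(g,1,1)=\rho_3(1,g,1)=\rho_3(g,g,1)=a .$$
Hence $a^2=a$, so $a=1$. For $|I|\ge2$ this shows that $\rho_I$ is trivial on each factor. Finally, $\rho_1$ is a restriction of $\rho_2$. The horizontal trivializations normalized at $x$ are then compatible, which proves the claim.

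By 5.2, pullback from $\mathrm D(\Omega)$ is fully faithful, so its image is closed under extensions. Thus the truncations $\tau^{\ge-j}E$ are pulled back from a tower in $\mathrm D(\Omega)$, and $E$ is pulled back from the limit of that tower. ∎

### 5.5. Proof of Theorem 5

Return to $T=\operatorname{Spec}R$, and let $p:\mathrm{Ran}(X)\times T\to T$. We already know that $p^*$ is fully faithful. Let $E$ be almost perfect, with restriction $E_0$ along $x$. Put $C_I=R\Gamma(X^I_T,E)$, which is almost perfect over $R$ by properness.

**Claim.** *The map $\lim_IC_I\to E_0$ is an isomorphism.*

*Proof of claim.* For $Q\in \mathrm D(R)$, consider the map
$$\theta_Q:R\mathrm{Hom}(E_0,Q)\to\operatorname{colim}_IR\mathrm{Hom}(C_I,Q).$$
Suppose first that $Q$ is the residue field of a prime of $R$. Extend scalars to its algebraic closure $\Omega$ and take duals. Then $\theta_Q$ becomes the map of the claim for $E_\Omega$. That map is an isomorphism by 5.2 and Lemma 5.4.

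Both sides of $\theta_Q$ are exact in $Q$. They commute with filtered colimits of modules, because $E_0$ and the $C_I$ are almost perfect. Every injective module is a filtered colimit of finite extensions of residue fields. So $\theta_Q$ is an isomorphism for injective $Q$, and hence for a dualizing complex $Q=\omega$.

Now apply $R\mathrm{Hom}(-,\omega)$ and use biduality for complexes with coherent cohomology. ∎

By adjunction, the claim gives a map $p^*E_0\to E$ which is the identity along $x$. On a geometric fiber both sides are constant, so the map is an isomorphism there by full faithfulness. Its cone is almost perfect with zero fibers, so the cone vanishes. This proves Theorem 5. ∎

## 6. Nonabelian Poincaré duality

Let $G$ be a smooth affine group scheme over $X$. Let $\mathrm{Gr}^{\mathrm{rat}}_G$ classify $G$-torsors with a rational section. Its fiber over $\mathcal P\in\mathrm{Bun}_G(T)$ is $\mathrm{Rat}(\mathcal P)$. Consider the following condition.

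**(T)** Every $G$-torsor on $X_T$ has a rational section fppf locally on $T$.

**Theorem 6.** *If $G$ satisfies* (R) *and* (T), *then $\mathrm{Gr}^{\mathrm{rat}}_G\to\mathrm{Bun}_G$ is contractible. If moreover $X$ is a curve, then $\mathrm{Gr}_{G,\mathrm{Ran}}\to\mathrm{Bun}_G$ is contractible.*

### 6.1. The hypotheses

Conditions (R) and (T) hold in the following cases.

- $X$ is a curve and $G$ is reductive over $A$. Étale locally $G$ is split, and the Weyl translates of its big cell give (R). Drinfeld and Simpson show that every $G$-torsor on $X_T$ is Zariski locally trivial after an étale cover of $T$ [DS, Thm. 2]. This gives (T), and proves statement (1).
- $X$ is a curve over a field, $G$ has connected fibers, and its generic fiber is semisimple and simply connected. This is the setting of [GL], and (T) is proved in [GL, 3.3]. After a finite extension of the ground field, the generic fiber is quasi-split. Its big cell is then open in an affine space, and finitely many translates of it give (R).
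- $X$ has any dimension and $G$ is $\mathrm{GL}_n$, $\mathrm{SL}_n$ or $\mathrm{Sp}_{2n}$. Here all torsors are Zariski locally trivial.

### 6.2. Proof of Theorem 6

By (T), the map $\mathrm{Gr}^{\mathrm{rat}}_G\to\mathrm{Bun}_G$ is fppf locally a product with fiber $\mathrm{Rat}(G)$. It is contractible by Theorem 4.

Now let $X$ be a curve. We show that $\mathrm{Gr}_{G,\mathrm{Ran}}\to\mathrm{Gr}^{\mathrm{rat}}_G$ is contractible. (For homology, this is [G2, Prop. A.2.2].) Its fiber over a $T$-point is the subfunctor $\mathcal I\subset\mathrm{Ran}(X)\times T$ of finite sets away from which the given rational section is regular. Taking unions defines an action
$$u:\mathrm{Ran}(X)\times\mathcal I\to\mathcal I.$$

As in 4.2, locally on $T$ the section is regular away from a relative effective divisor of positive degree. After an fppf cover, that divisor is a sum of sections. So we may assume that there is a point $a\in\mathcal I(T)$.

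Let $\mathcal F$ be a coefficient system. By Theorem 5, the projection $\mathrm{Ran}(X)\times\mathcal I\to\mathcal I$ induces an equivalence on $\mathcal F$. So its two sections $i\mapsto(i,i)$ and $i\mapsto(a,i)$ induce homotopic maps on $\mathcal F$. Composing with $u$, we find that $i\mapsto a\cup i$ induces the identity of $\mathcal F(\mathcal I)$.

That map factors over $T$ as
$$\mathcal I\hookrightarrow\mathrm{Ran}(X)\times T\xrightarrow{\ a\,\cup\,-\ }\mathcal I .$$
Thus $\mathcal F(T)\to\mathcal F(\mathcal I)$ is a retract, up to homotopy, of the equivalence $\mathcal F(T)\to\mathcal F(\mathrm{Ran}(X)\times T)$. It is therefore an equivalence. ∎

### 6.3. $\mathrm{Bun}_G$ behaves like a proper scheme

Let $X$ be a curve and $G$ a split reductive group. Then $\mathrm{Gr}_{G,\mathrm{Ran}}$ is the colimit of the Grassmannians over the $X^I$, which are ind-projective [HR, Sect. 3]. So we may write $\mathrm{Gr}_{G,\mathrm{Ran}}=\operatorname{colim}_\alpha Y_\alpha$, with each $Y_\alpha$ projective over $A$.

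**Corollary.**

1. *If $A$ is complete with respect to an ideal $\mathfrak a$, then*
$$\mathrm{APerf}(\mathrm{Bun}_G)\xrightarrow{\ \sim\ }\lim_n\mathrm{APerf}(\mathrm{Bun}_G\otimes A/\mathfrak a^n).$$
2. *Let $A$ be a field, let $G$ be semisimple, and let $E$ be a perfect complex of bounded Tor-amplitude on $\mathrm{Bun}_G$. Then each $H^i(\mathrm{Bun}_G,E)$ is finite-dimensional.*

*Proof.* Part 1 holds for each $Y_\alpha$, by Grothendieck's existence theorem for almost perfect complexes on proper schemes [L, 8.5]. Take the limit over $\alpha$ and apply Theorem 6 to both sides.

For part 2, Theorem 6 expresses $R\Gamma(\mathrm{Bun}_G,E)$ as a limit of perfect complexes. It is therefore the dual of a complex. So the dimension of each $H^i$ is either finite or uncountable.

On the other hand, $\mathrm{Bun}_G$ is smooth, and it has quasicompact opens $U$ whose complements have arbitrarily large codimension [BDh, Sect. 5]. By the vanishing of local cohomology, $H^i(\mathrm{Bun}_G,E)=H^i(U,E)$ for a suitable $U$. The latter has countable dimension. ∎

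In characteristic zero, finiteness was deduced from contractibility in [G1].

### 6.4. Infinitesimal Hecke modifications

Let $X$ be a curve and $G$ any smooth affine group scheme over $X$. Let $\mathcal H_m(T)$ classify chains
$$\mathcal P_0\dashrightarrow\mathcal P_1\dashrightarrow\cdots\dashrightarrow\mathcal P_m$$
of rational isomorphisms of $G$-torsors on $X_T$ which are regular everywhere over $T_{\mathrm{red}}$. These form a groupoid $\mathcal H_\bullet$ acting on $\mathrm{Bun}_G$.

**Corollary.** *We have $\mathrm D((\mathrm{Bun}_G)_{\mathrm{dR}})\simeq\lim_{[m]}\mathrm D(\mathcal H_m)$. That is, a crystal on $\mathrm{Bun}_G$ is the same as an $\mathcal H$-equivariant quasicoherent complex.*

*Proof.* Since $\mathrm{Bun}_G$ is smooth, its de Rham prestack is the geometric realization of the Čech nerve of $\mathrm{Bun}_G\to(\mathrm{Bun}_G)_{\mathrm{dR}}$. Remembering the isomorphisms only over $T_{\mathrm{red}}$ maps $\mathcal H_\bullet$ to this nerve. In each degree, the fibers are products of functors of lifts of rational sections of the smooth schemes $\mathrm{Isom}(\mathcal P_{i-1},\mathcal P_i)$. So each map is a $\mathrm D$-equivalence by Theorem 3. ∎

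## 7. The Ran space of the affine line

Let $k$ be algebraically closed of characteristic $p>0$. A finite group is *quasi-$p$* if it is generated by its Sylow $p$-subgroups.

**Theorem 7.** *There is a connected $\Gamma$-torsor on $\mathrm{Ran}(\mathbb A^1_k)$ if and only if the finite group $\Gamma$ is quasi-$p$.*

### 7.1. Proof of Theorem 7

For a nonempty finite set $I$, consider Dickson's polynomial
$$Q_I(z)=\prod_{a\in\mathbb F_p^I}\Big(z-\sum_{i\in I}a_ix_i\Big).$$
Let $c_I\in\mathcal O(\mathbb A^I)$ be the coefficient of $z^{p^{|I|-1}}$.

Let $I\to J$ be a surjection, and put $q=p^{|I|-|J|}$. The summation map $\mathbb F_p^I\to\mathbb F_p^J$ is surjective with fibers of size $q$. So the diagonal $\mathbb A^J\to\mathbb A^I$ pulls $Q_I$ back to $Q_J^q$, and $c_I$ back to $c_J^q$. Thus the functions
$$c_I^{1/p^{|I|}}:(\mathbb A^I)_{\mathrm{perf}}\to\mathbb A^1$$
on the perfections are compatible with all surjections.

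Finite étale covers are unchanged by perfection. Hence every $\Gamma$-torsor $\mathcal P$ on $\mathbb A^1$ pulls back to a $\Gamma$-torsor on $\mathrm{Ran}(\mathbb A^1)$.

If $\Gamma$ is quasi-$p$, we may choose $\mathcal P$ connected, by Raynaud's theorem [Ra]. For $|I|=1$, the function above is $-(x^{1/p})^{p-1}$. Up to an automorphism of the perfection, this is a cyclic cover of degree $p-1$. Since $\Gamma$ has no nontrivial quotient of order prime to $p$, that cover is linearly disjoint from $\mathcal P$. So the pullback of $\mathcal P$ is already connected over $\mathbb A^1\subset\mathrm{Ran}(\mathbb A^1)$.

Conversely, affine spaces have no nontrivial connected Galois étale covers of degree prime to $p$. A torsor on $\mathrm{Ran}(\mathbb A^1)$ under a group of order prime to $p$ is therefore trivial on each $\mathbb A^I$. The trivializations normalized at the origin are compatible. So the group of a connected torsor has no nontrivial quotient of order prime to $p$, which means that it is quasi-$p$. ∎

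### 7.2. Line bundles over the dual numbers

**Corollary.** *We have $H^1(\mathrm{Ran}(\mathbb A^1_k),\mathcal O)\neq0$. For $S=\operatorname{Spec}k[\epsilon]/\epsilon^2$, some line bundle on $S\times\mathrm{Ran}(\mathbb A^1_k)$ is not pulled back from $S$.*

*Proof.* Take a connected $\mathbb Z/p$-torsor. Suppose that the induced $\mathbb G_a$-torsor were trivial. Then our torsor would be given by $y^p-y=g$, for a function $g$ on $\mathrm{Ran}(\mathbb A^1)$.

Applying Lemma 5.1 to each homogeneous component of $g$ shows that $g$ is constant. The $\mathbb Z/p$-torsor would then be trivial, a contradiction.

The second assertion follows from the splitting $\mathcal O[\epsilon]^\times=\mathcal O^\times\times(1+\epsilon\mathcal O)$. ∎

*Remark.* The vanishing of this $H^1$ is asserted in [T, Lem. 6.3.2], by a Künneth argument. When $R\Gamma(X,\mathcal O)$ is infinite-dimensional, the Künneth formula for $X^I\times X^J$ need not survive the limit over $I$ and $J$.
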